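\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\tS}{\widetilde S}
\newcommand{\tT}{\widetilde T}
\newcommand{\tH}{\widetilde H}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\mult}{\operatorname{mult}}
\title[Singularities and canonical volumes of threefolds]{A Noether inequality for the singularities\\ of threefolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the Chern number $K\cdot c_2$ of a minimal threefold of general type is at most an absolute constant times its canonical volume, with no assumption on the Cartier index. Consequently the sum of the indices in Reid's basket is bounded linearly by the volume. Both bounds have the optimal order. We deduce a plurigenus formula with a uniform error term, and subexponential bounds for the Cartier index, for the degree of a pluricanonical embedding, and for the number of canonical volumes below a given value.
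\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Noether's inequality bounds the second Chern number of a minimal surface of general type linearly in terms of its volume. A minimal threefold is usually singular, and its singular points contribute to the corresponding Chern number in proportion to their indices. We show that a linear bound still holds. The volume therefore controls all these indices at once.

The ground field is $\mathbb C$. A \emph{minimal threefold} is a projective $\QQ$-factorial terminal threefold $Y$ with $K_Y$ nef. We assume that $Y$ is of general type and put
\[
V=K_Y^3,\qquad P_m=h^0(Y,mK_Y),\qquad \chi=\chi(\OO_Y).
\]
Its basket $\mathcal B$ is the list of quotient singularities $(b,r)=\frac1r(1,-1,b)$ occurring in Reid's Riemann--Roch formula. The main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every minimal threefold $Y$ of general type satisfies
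\[
K_Y\cdot c_2(Y)\le C\,K_Y^3 .
\]
\end{theorem}

Miyaoka proved that $K_Y\cdot c_2(Y)\ge K_Y^3/3$ \cite{Miy}, so the two numbers are always comparable. For the singularities this has the following consequence.

\begin{theorem}\label{thm:basket}
There is an absolute constant $C$ such that every minimal threefold of general type satisfies
\[
\sum_{(b,r)\in\mathcal B} r\le C\,V .
\]
The right-hand side cannot be replaced by a function of smaller order in $V$.
\end{theorem}

\begin{theorem}\label{thm:rr}
There is an absolute constant $C$ such that, for every minimal threefold of general type and every $m\ge2$,
\[
\Bigl|P_m-\frac{m(m-1)(2m-1)}{12}\,V\Bigr|\le C\,mV .
\]
\end{theorem}

We also obtain a quantitative form of boundedness.

\begin{theorem}\label{thm:count}
There is an absolute constant $C$ with the following property. Let $v\ge2$, put $\Lambda=\exp(C\sqrt{v\log v})$, and consider the minimal threefolds of general type with $V\le v$.
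\begin{enumerate}
\item[(a)] Each has Cartier index at most $\Lambda$, and its canonical model is embedded by $|mK|$ for some $m\le\Lambda$.
\item[(b)] They have at most $\Lambda$ different volumes.
\item[(c)] They have at most $\exp(Cv^{2/3})$ different sequences of plurigenera.
\end{enumerate}
\end{theorem}

Threefolds of bounded volume are birationally bounded, by Hacon--McKernan, Takayama and Tsuji \cite{HM,Tak,Tsu}. At the smallest volumes much more is known. Building on the basket theory of Chen--Chen \cite{CC}, Bie--Du--Yu proved the sharp bounds $V\ge1/30$ for positive geometric genus \cite{BDY1} and $V\ge1/420$ in general \cite{BDY2}. Their enumerations begin by deriving a bound for the local indices from Riemann--Roch. This step depends on the small values of the invariants; see \cite[Appendix B]{BDY1}. In general Riemann--Roch controls the numerators, through $\sum b=10\chi+5P_2-P_3$. It does not directly control the denominators, because the contribution of $(1,r)$ to any fixed plurigenus has a finite limit as $r\to\infty$.

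For arbitrary volume, linear bounds are known for $p_g$ by Chen--Chen--Jiang \cite{CCJ}, for $\chi$ by Chen--Hacon \cite{CH}, and for the number of holomorphic forms by Chen--Jiang \cite{CJ}. When $Y$ is Gorenstein, $K_Y\cdot c_2=-24\chi$, so Theorem~\ref{thm:main} follows from the last of these. For smooth varieties with ample canonical bundle, Chern numbers can be bounded by making a fixed twist of the cotangent bundle nef; see for example \cite{DS}. We follow that plan, although no fixed multiple of $K_Y$ is Cartier. Cascini--Zhang \cite{CZ} bounded the basket by the Picard number of a smooth model, and Cascini--Tasin \cite{CT} applied this to bound the volume by Betti numbers.

The constant in Theorem~\ref{thm:main} can be computed from the proof, but it is enormous and we do not determine its best value. We also leave open whether a single index can be comparable to $V$, and whether the bounds in Theorem~\ref{thm:count} are optimal.

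The proof runs as follows. Differentials of pluricanonical sections of fixed degree generate a twist of the cotangent sheaf outside a divisor $J$. Along a component $T$ of $J$, the cotangent sheaf could be very negative if $T$ were covered by rational curves of small canonical degree. We give $T$ the coefficient $1/14$ and run a minimal model programme. The gap theorem of Jiang \cite{Jia} and Liu--Xiao \cite{LX} shows that $T$ survives. On the new model, Northcott's inequality bounds its multiplicities by $28$, whatever the indices of the threefold.

The main step is then a statement about Weil divisors on normal surfaces of bounded multiplicity. Birkar \cite{Bir} proved results of this kind for $\epsilon$-lc varieties, and we borrow his reduction to a Mori fibre space. Our surfaces need not be log canonical. We treat them by Diophantine approximation, followed by rounding along sequences of infinitely near points.

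Section~2 recalls the results we quote and proves two local estimates. Section~3 proves the statement on surfaces, and Section~4 applies it to the components of $J$. The four theorems are proved in Section~5.

\section{Preliminaries}

\subsection{Models, Chern numbers, and baskets}\label{sec:models}

Let $g:Y\to Z$ be the morphism to the canonical model. We write $K$ for $K_Z$ and for its pullbacks. The notation $D\ge_\QQ D'$ means that $D-D'$ is $\QQ$-linearly equivalent to an effective divisor. On a normal surface we use Mumford's pullback and intersection product.

By definition $K_Y\cdot c_2(Y)=K\cdot c_2(W)$ for a resolution $W\to Y$ which is an isomorphism over the smooth locus. Reid's formulas \cite[\S10]{YPG} are
\begin{gather}
\sum_{(b,r)\in\mathcal B}\Bigl(r-\frac1r\Bigr)=K_Y\cdot c_2(Y)+24\chi,\label{eq:reid}\\
P_m=\frac{m(m-1)(2m-1)}{12}V-(2m-1)\chi+\sum_{(b,r)\in\mathcal B}\sum_{j=1}^{m-1}\frac{\overline{jb}\,(r-\overline{jb})}{2r}\quad(m\ge2),\label{eq:rr}
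\end{gather}
where the bar denotes the least nonnegative residue modulo $r$. The Cartier index of $K_Y$ is the least common multiple of the numbers $r$. By \cite[Theorem 1]{CH}, there is an absolute constant $c_0$ with
\begin{equation}\label{eq:ch}
\chi\le c_0V.
\end{equation}

Outside a finite set, $Z$ is locally analytically the product of a disc and a smooth or Du Val surface germ \cite[\S1]{C3f}. After enlarging the finite set, $g$ is there the product of the disc and the minimal resolution. Call this open set $Z^\circ$.

For $N$ large and divisible, a general $H\in|NK_Z|$ lies in $Z^\circ$ and meets its singular curves transversally. Thus $H$ has Du Val singularities, $\tH=g^{-1}(H)$ is its minimal resolution, and
\begin{equation}\label{eq:c2H}
\deg c_2(\Omega_Y|_{\tH})=N\,K_Y\cdot c_2(Y).
\end{equation}

\subsection{The Jacobian divisor}\label{sec:jac}

Fix $m_0$ such that $|m_0K|$ is birational for every threefold of general type; one may take $m_0=57$ \cite{Che}. Choose $s_0,\dots,s_3\in H^0(Z,m_0K)$ with algebraically independent ratios $s_i/s_0$, $1\le i\le3$. The expressions
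\[
\theta_i=s_0\,ds_i-s_i\,ds_0\qquad(1\le i\le3)
\]
are sections of $\Omega_Z(2m_0K)$ on $Z^\circ$. Here $\Omega_Z$ is the sheaf of K\"ahler differentials, not its reflexive hull.

Their wedge product gives a nonzero section of $\lambda K$, where $\lambda=6m_0+1$. Let $J$ be its divisor on $Z$. The $\theta_i$ generate $\Omega_Z(2m_0K)$ at every smooth point outside $J$.

\subsection{Discrepancies and semipositivity}

We use the following three theorems.

\begin{theorem}[Gap theorem, \cite{Jia,LX}]\label{thm:gap}
A normal $\QQ$-Gorenstein threefold with minimal log discrepancy greater than $12/13$ has canonical singularities.
\end{theorem}

\begin{theorem}[Campana--P\u aun, \cite{CP}]\label{thm:cp}
Let $U$ be a smooth projective surface and $L$ a semiample $\QQ$-divisor. If $K_U+mL$ is pseudoeffective for a rational number $m>0$, then every invertible subsheaf $M\subset\Omega_U$ satisfies
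\[
(K_U+mL-M)\cdot L\ge0.
\]
\end{theorem}

This is the semipositivity of quotients of the orbifold cotangent sheaf, applied to a smooth boundary $\QQ$-linearly equivalent to $mL$.

\begin{theorem}[Bogomolov, \cite{Bog}]\label{thm:bog}
Let $\mathcal V$ be a rank-two bundle on a smooth projective surface with $c_1^2>4c_2$. It has an invertible subsheaf $M$ such that $A=2M-c_1$ has positive degree on ample divisors and $A^2\ge c_1^2-4c_2$.
\end{theorem}

\subsection{Two local estimates}

The first estimate does not depend on the index or the multiplicity of the ambient point.

\begin{lemma}[Multiplicity of a boundary]\label{lem:mult}
Let $X$ be a projective $\QQ$-factorial terminal threefold and $T$ a prime divisor. If $(X,tT)$ is canonical and $t>0$, then $\mult_xT\le2/t$ for every closed point $x\in T$.
\end{lemma}

\begin{proof}
Take a resolution $\mu:W\to X$, an isomorphism over $X_{\rm reg}\setminus\{x\}$, with $\mathfrak m_x\OO_W=\OO_W(-E)$. Write
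\[
K_W=\mu^*K_X+\sum a_iE_i,\qquad \mu^*T=T_W+\sum b_iE_i.
\]
We have $tb_i\le a_i$. Also $E_i\cdot E^2\ge0$, since $-E$ is $\mu$-nef. Therefore
\[
t\mult_xT=-t\,T_W\cdot E^2=t\sum b_iE_i\cdot E^2\le K_W\cdot E^2.
\]
It remains to prove $K_W\cdot E^2\le2$.

For $i>0$ the length of $R^i\mu_*\OO_W(-kE)$ is $O(k)$. Indeed, $\mu$ factors through the normalized blowup of $x$. On that blowup $-E$ descends to a relatively ample divisor, and the higher direct images of $\OO_W$ are supported in dimension at most one. Riemann--Roch on $W$ now gives
\[
\operatorname{length}\bigl(\OO_X/\mu_*\OO_W(-kE)\bigr)=\frac{E^3}{6}k^3+\frac{K_W\cdot E^2}{4}k^2+O(k).
\]
The left side is at most
\[
\operatorname{length}(\OO_X/\mathfrak m_x^k)=\frac{e_0}6k^3+\frac{e_0-e_1}2k^2+O(k),
\]
where $e_0=E^3$ and $e_1$ are the first two Hilbert coefficients. The local ring is Cohen--Macaulay, so Northcott's inequality \cite{Nor} gives $e_0-e_1\le1$. Comparing the coefficients of $k^2$ completes the proof.
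\end{proof}

Next let $\rho$ be the minimal resolution of a Du Val germ, with exceptional curves $E_1,\dots,E_n$. For a reduced curve germ $\Gamma$ with strict transform $\Gamma'$, put
\[
\gamma(\Gamma)=(\rho^*\Gamma-\Gamma')\cdot\Gamma'.
\]
Let $\mathfrak j$ be the Jacobian ideal of the surface, and let $j(\Gamma)$ be its colength on the normalization of $\Gamma$.

\begin{lemma}[Curves through a Du Val point]\label{lem:duval}
We have $j(\Gamma)\le120\,\gamma(\Gamma)$.
\end{lemma}

\begin{proof}
Let $d_i\ge1/2$ be the diagonal entries of the inverse Cartan matrix. All its entries are positive, and the numbers $\Gamma'\cdot E_i$ are nonnegative integers. Hence $\gamma(\Gamma)\ge\sum d_i\,\Gamma'\cdot E_i$. It suffices to find, at each point $p$ of the exceptional locus, an element of $\mathfrak j$ whose divisor near $p$ is at most $120\sum d_iE_i$.

The ideal $\mathfrak j$ has colength $n$, so it contains $\mathfrak m^n$. The pullback of $\mathfrak m$ defines the fundamental cycle, whose coefficients are at most six. This settles the points $p$ for which $d_i\ge n/20$ whenever $p\in E_i$. In particular it settles $n\le10$. Assume now that $n>10$.

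For $A_n$, given by $xy=z^{n+1}$, we have $d_i=i(n+1-i)/(n+1)$. By symmetry we may assume $p\in E_i$ with $i<n/10$. Near $p$, the element $x\in\mathfrak j$ has divisor $\sum lE_l$, and $l\le2d_l$ for the curves through $p$.

For $D_n$, given by $x^2+y^2z+z^{n-1}=0$, number the long arm from its free end. Then $d_i=i$ for $i\le n-2$, and $d_{n-1}=d_n=n/4$. Thus we may assume $p\in E_i$ with $i<n/20$. Up to constants, the binary dihedral invariants are $y=u^{2n-4}+v^{2n-4}$ and $z=u^2v^2$. Near $p$, it follows that $y$ has divisor $\sum lE_l$ and that $z$ vanishes twice along each $E_l$. Hence $y^2+(n-1)z^{n-2}\in\mathfrak j$ has divisor $2\sum lE_l$ there.
\end{proof}

\section{Weil divisors on surfaces of bounded multiplicity}

This section proves the following proposition.

\begin{proposition}[A uniform pseudoeffective threshold]\label{prop:surface}
For every integer $k\ge1$ there is an integer $m_1(k)$ with the following property. Let $S$ be a normal projective surface whose points have multiplicity at most $k$. Let $L$ be a nef and big $\QQ$-Cartier integral Weil divisor with $L\ge_\QQ K_S$. If $\rho:\tS\to S$ is the minimal resolution, then $K_{\tS}+m_1(k)\rho^*L$ is pseudoeffective.
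\end{proposition}

The surface $\PP(1,1,k)$ with $L=\OO(1)$ shows that the dependence on $k$ is necessary.

Throughout the section we write $L$ also for $\rho^*L$. We suppose that $K_{\tS}+mL$ is not pseudoeffective for an integer $m\ge4$, and we shall bound $m$. A quantity is \emph{bounded} if its absolute value is at most a number depending only on $k$.

A curve on $\tS$ is \emph{exceptional} if $\rho$ contracts it. A \emph{cluster} is a connected component of the union of the exceptional curves. Every exceptional curve $E$ satisfies $K_{\tS}\cdot E\ge0$. Write
\[
K_{\tS}+\Delta=\rho^*K_S,\qquad\Delta\ge0.
\]
If $K_{\tS}\cdot E>0$, then $\Delta\cdot E=-K_{\tS}\cdot E$ and adjunction give
\begin{equation}\label{eq:third}
\operatorname{coeff}_E\Delta\ge\frac{K_{\tS}\cdot E}{-E^2}\ge\frac13.
\end{equation}

\subsection{A ruling of small degree}

\begin{lemma}\label{lem:ruling}
There is a fibration of $\tS$ over a smooth curve, with general fibre $F\simeq\PP^1$, such that
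\[
0<L\cdot F\le3/m,\qquad \Delta\cdot F\le3.
\]
The sum $G$ of the horizontal exceptional curves is nonzero, and $G\cdot F$ is bounded.
\end{lemma}

\begin{proof}
Contract the exceptional curves of canonical degree zero, which are $(-2)$-curves. On the resulting Du Val surface run a $(K+mL)$-minimal model programme. The pushforward of $L$ stays nef, so each step is $K$-negative and preserves Du Val singularities. We reach a Mori fibre space $S_2$ on whose fibres $K+mL$ is negative.

If its base is a curve, use the induced fibration of $\tS$. Then $L\cdot F<2/m$, and all exceptional $(-2)$-curves are vertical.

Otherwise $S_2$ is a Du Val del Pezzo surface of Picard number one. The morphism $\tau:\tS\to S_2$ factors through its minimal resolution $S_3$. Nefness gives $L\le\tau^*\tau_*L$, so $-\tau^*K_{S_2}-mL$ is pseudoeffective.

If $S_3\ne\PP^2$, choose a $\PP^1$-fibration on $S_3$. Again $L\cdot F\le2/m$. The horizontal exceptional $(-2)$-curves come from the at most eight $(-2)$-curves of $S_3$. Their degrees on $F$ have an absolute bound, because del Pezzo lattices contain only finitely many roots and conic classes.

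If $S_3=\PP^2$, then $\tS\ne\PP^2$, since $m\ge4$. Use the pencil of lines through a point blown up by $\tau$. Then $L\cdot F\le3/m$. At most one exceptional $(-2)$-curve is horizontal, and it is a section.

In every case $L\cdot F>0$, since $L$ is big. Moreover
\[
\Delta\cdot F=2+\rho^*K_S\cdot F\le2+L\cdot F\le3.
\]
By \eqref{eq:third}, the remaining horizontal exceptional curves have total degree at most nine. Finally $G\ne0$, because $L\cdot F$ is not an integer.
\end{proof}

\subsection{The singular points}

Bounded multiplicity alone does not bound the canonical degrees of the exceptional curves. The ruling provides the additional constraint.

\begin{lemma}\label{lem:kappa}
There is a bounded integer $\kappa\ge1$ such that every cluster $\mathcal C$ satisfies
\[
\sum_{E\subset\mathcal C}K_{\tS}\cdot E\le\kappa.
\]
In particular, $E^2\ge-\kappa-2$ for every exceptional curve $E$.
\end{lemma}

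\begin{proof}
Let $\Xi$ be the fundamental cycle of a cluster, and let $p$ be the length of $R^1\rho_*\OO_{\tS}$. By \cite{Wag}, $-\Xi^2$ is at most the multiplicity of the singular point. Since $h^1(\OO_\Xi)\le p$, we obtain
\[
K_{\tS}\cdot\Xi=-\Xi^2-2\chi(\OO_\Xi)\le k+2p-2.
\]
The Leray sequence and duality give $p\le h^1(\OO_{\tS})+h^0(K_S)$. It suffices to bound these two terms.

Fix a component $E$ of $G$, and now take for $\Xi$ the fundamental cycle of its cluster. Let $E^*$ be the exceptional $\QQ$-divisor with coefficient one along $E$ which is orthogonal to every other exceptional curve. Negative definiteness gives $E\le E^*\le\Xi$. Both $-E^*$ and $-\Xi$ are $\rho$-nef, so
\[
0<e:=-(E^*)^2\le-\Xi^2\le k.
\]
By Lemma~\ref{lem:ruling},
\[
2p_a(E)-2<K_{\tS}\cdot E\le K_{\tS}\cdot E^*=e\operatorname{coeff}_E\Delta\le3k.
\]
As $E$ dominates the base of the ruling, this bounds the genus $h^1(\OO_{\tS})$ of the base.

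The coefficient of $E$ in $\rho^*\rho_*F$ is $F\cdot E^*/e\ge1/k$. Hence $\rho^*\rho_*F\cdot F\ge1/k$. Suppose that $h^0(K_S)\ge2$. Since $\rho^*K_S\cdot F<1$, the moving part of $|K_S|$ on $\tS$ has degree zero on $F$. It therefore consists of at least $h^0(K_S)-1$ fibres. Thus
\[
\frac{h^0(K_S)-1}{k}\le\rho^*K_S\cdot F<1,
\]
and $h^0(K_S)\le k$.
\end{proof}

\subsection{A relatively minimal model}

The number of blowups from a $\PP^1$-bundle to $\tS$ need not be bounded. We bound only those centred on images of exceptional curves.

\begin{lemma}\label{lem:model}
There is a birational morphism $\sigma:\tS\to S_0$ onto a $\PP^1$-bundle over the base of the ruling with the following property. Let $G_1,\dots,G_u$ be the exceptional curves not contracted by $\sigma$. Put $G_i'=\sigma(G_i)$ and $G'=\sigma_*G$. Then $u$, $G_i'\cdot F$ and $G_i'\cdot G'$ are bounded. The sum of the multiplicities of the strict transforms of $\sum G_i'$, at all points blown up by $\sigma$, is at most a bounded integer $M\ge1$.
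\end{lemma}

\begin{proof}
Put $d=G\cdot F$. By Lemmas~\ref{lem:ruling} and \ref{lem:kappa} and negative definiteness, $K_{\tS}\cdot G$ and all intersection numbers between components of $G$ are bounded.

Choose $\sigma$ with $(G')^2$ minimal. Let $n_j$ be the multiplicities of $G'$ at the blown-up points, including the infinitely near ones. An elementary transformation at a blown-up point of $S_0$ gives another model dominated by $\tS$, and changes $(G')^2$ by $(d-n_j)^2-n_j^2$. Thus $n_j\le d/2$ at these points, and hence at all of them.

Let $q$ be the genus of the base. On a $\PP^1$-bundle one has
\[
K_{S_0}\cdot G'+(G')^2/d=d(2q-2).
\]
Consequently
\[
\frac12\sum n_j\le\sum n_j\Bigl(1-\frac{n_j}d\Bigr)=K_{\tS}\cdot G+\frac{G^2}d-d(2q-2)\le K_{\tS}\cdot G+2d.
\]
This bounds $\sum n_j$ and proves the assertions for the horizontal $G_i$.

A vertical $G_i'$ is a fibre of $S_0$. It carries $-G_i^2\le\kappa+2$ blown-up points, so it only remains to bound the number of such fibres. At most $\sum n_j$ of them contain a blown-up point of $G'$. Suppose there are $s$ others. Their strict transforms are pairwise disjoint and meet $G$. If $R$ is the sum of these strict transforms, negative definiteness gives
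\[
0>\Bigl(G+\frac R{\kappa+2}\Bigr)^2\ge G^2+\frac s{\kappa+2}.
\]
Thus $s$ is bounded.
\end{proof}

\subsection{Rounding the coefficients}

Put $N_0=\kappa+\kappa(M+\kappa)$.

\begin{lemma}[Rounding]\label{lem:round}
Let $D$ be a nef $\QQ$-divisor on $\tS$ with integral coefficients along all nonexceptional curves. Suppose that
\[
\sigma_*D=\sum_{i=1}^u\delta_iG_i',\qquad|\delta_i|\le\eta<\frac1{2^{N_0}M}.
\]
Let $\mathcal C$ be a cluster containing some $G_l$. Then $\operatorname{coeff}_\Gamma D\le0$ for every nonexceptional irreducible curve $\Gamma$ meeting $\mathcal C$.
\end{lemma}

\begin{proof}
If $\sigma$ does not contract $\Gamma$, the coefficient is zero. Otherwise let $p_1,\dots,p_n$ be the sequence of infinitely near points leading to $\Gamma$. Write $S^{(j)}\to S^{(j-1)}$ for the blowup of $p_j$, with $S^{(0)}=S_0$. Let $E_j$ denote the new curve and all its strict transforms. Thus $p_{j+1}\in E_j$ and $E_n=\Gamma$, and $\tS$ dominates every $S^{(j)}$.

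Let $\nu_j$ be the multiplicity at $p_j$ of the strict transform of $\sum G_i'$. These numbers are nonincreasing with sum at most $M$. Hence $\nu_j=0$ for $j>M$. Put $c_j=\operatorname{coeff}_{E_j}D$. The pushforward of $D$ to $S^{(j)}$ has nonnegative degree on $E_j$, so
\begin{equation}\label{eq:prox}
c_j\le\eta\nu_j+\sum_{i<j,\ p_j\in E_i}c_i .
\end{equation}

Besides $E_{j-1}$, at most one curve $E_i$ with $i<j$ passes through $p_j$. When it exists, call it the \emph{older parent} of $j$. If $E_i$ is the older parent of $s\ge1$ indices, then $E_i^2\le-2-s$ on $\tS$, and hence $K_{\tS}\cdot E_i\ge s$. Lemma~\ref{lem:kappa} therefore has two consequences:
\begin{enumerate}
\item[(i)] at most $\kappa$ indices have their older parent in $\mathcal C$;
\item[(ii)] any one exceptional curve is the older parent of at most $\kappa$ indices.
\end{enumerate}

We claim that at most $M+\kappa$ of the curves $E_1,\dots,E_{n-1}$ lie outside $\mathcal C$. Suppose that $M\le i<n$ and $E_i\not\subset\mathcal C$. The image of $\mathcal C$ in $S^{(i)}$ is connected. It contains $p_{i+1}$, because $\mathcal C$ meets $\Gamma$. It also contains a curve, namely the image of $G_l$. Hence it contains a curve through $p_{i+1}$. Since $\nu_{i+1}=0$, this curve is one of the $E_h$ with $h<i$. Thus $i+1$ has its older parent in $\mathcal C$, and the claim follows from (i).

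Call $j$ \emph{bad} if it has an older parent which is exceptional. By (i), (ii) and the claim, there are at most $N_0$ bad indices.

Put $b_j=\max(0,c_1,\dots,c_j)$. If $b_{j-1}<1$, integrality gives $c_i\le0$ for every nonexceptional $E_i$ with $i<j$. In that case \eqref{eq:prox} yields
\[
b_j\le\begin{cases}2b_{j-1}+\eta\nu_j&\text{if $j$ is bad},\\ b_{j-1}+\eta\nu_j&\text{otherwise}.\end{cases}
\]
By induction, $b_j\le2^{N_0}M\eta<1$ for all $j$. As $c_n$ is an integer, $c_n\le0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Choose a bounded integer $1/\eta$ such that
\[
\eta<\frac1{2^{N_0}M},\qquad\eta\sum G_i'\cdot F<\frac12,\qquad\eta\sum|G_i'\cdot G'|<\frac12.
\]
The divisor $\sigma_*L$ is integral outside the curves $G_i'$. Dirichlet's approximation theorem gives an integer $1\le a\le\eta^{-u}$ and an integral divisor $A$ on $S_0$ with
\[
a\,\sigma_*L=A+\sum\delta_iG_i',\qquad|\delta_i|\le\eta.
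\]

Let $\mathcal E_j$ be the total transform on $\tS$ of the curve created by the $j$th blowup of $\sigma$. This divisor is contained in a fibre, so $0\le L\cdot\mathcal E_j\le L\cdot F\le3/m$. Since $L\cdot G=0$,
\[
0\le\sigma_*L\cdot G'=\sum n_j\,L\cdot\mathcal E_j\le3M/m.
\]
Suppose that $m>6M\eta^{-u}$. Then the integers $A\cdot F$ and $A\cdot G'$ have absolute value less than one, so they vanish. As $F$ and $G'$ span $N^1(S_0)_\QQ$, we have $A\equiv0$.

Thus $D=aL-\sigma^*A\equiv aL$ satisfies the hypotheses of Lemma~\ref{lem:round}. Let $\mathcal C$ be a cluster containing some $G_l$, and let $D_{\mathcal C}$ be the part of $D$ supported on it. For every curve $E\subset\mathcal C$, the lemma gives $(D-D_{\mathcal C})\cdot E\le0$. Since $D\cdot E=0$, we obtain $D_{\mathcal C}\cdot E\ge0$. Negative definiteness now gives $D_{\mathcal C}\le0$.

Hence all $\delta_i$ are nonpositive, and
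\[
aL\cdot F=\sum\delta_i\,G_i'\cdot F\le0.
\]
This contradicts Lemma~\ref{lem:ruling}. Therefore $m\le6M\eta^{-u}$, which is bounded.
\end{proof}

\section{The components of the Jacobian divisor}

We return to the threefolds $Y$ and $Z$. Let $T\subset Y$ be the strict transform of a prime component of $J$. Let $\tT$ be the minimal resolution of its normalization, with induced map $h:\tT\to Y$. The divisor $L=h^*K$ is semiample and big.

\subsection{A terminal pair}

\begin{proposition}\label{prop:psef}
There is an absolute constant $m_2\ge1$ such that $K_{\tT}+m_2L$ is pseudoeffective.
\end{proposition}

\begin{proof}
Choose a resolution $W\to Y$ on which the strict transform $T_W$ is smooth. For a rational number $0<t<1/13$, run a $(K_W+tT_W)$-minimal model programme \cite{KM}. It ends with a minimal model $Y_t$, since $K_W$ is big.

\smallskip\noindent\textbf{The divisor is not contracted.}
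Suppose that the programme contracts $T_W$. Then $K_{Y_t}$ is nef. Every divisor $E$ over $Y_t$ has discrepancy
\[
a(E,Y_t)\ge a(E,W,tT_W)\ge-t.
\]
By Theorem~\ref{thm:gap}, $Y_t$ has canonical singularities, so it admits a birational morphism to $Z$. Then $T$ is exceptional over $Z$, contrary to its definition.

Thus $T_W$ survives as a divisor $T_t$. The pair $(W,tT_W)$ is terminal, and only divisors of coefficient zero have been contracted. Hence $(Y_t,tT_t)$ is terminal. In particular $Y_t$ has isolated singularities. By the base point free theorem, $K_{Y_t}+tT_t$ is semiample. It follows that $T_W$ is not in the stable base locus of $K_W+tT_W$.

\smallskip\noindent\textbf{The surface and its Weil divisor.}
Take $t=1/14$, let $S$ be the normalization of $T_t$, and put
\[
P=14K_{Y_t}+T_t,\qquad L_S=P|_S.
\]
Since $P$ is Cartier outside finitely many points, $L_S$ is a nef $\QQ$-Cartier integral Weil divisor class.

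To see that $L_S$ is big, write
\[
K_W+\tfrac1{14}T_W=\tfrac1{28}K_W+\tfrac{27}{28}\bigl(K_W+\tfrac2{27}T_W\bigr).
\]
Multiples of the first summand map $T_W$ onto a surface. Since $2/27<1/13$, the second has an effective representative not containing $T_W$. Thus multiples of $P$ map $T_t$ onto a surface.

Adjunction gives $K_S\le_\QQ(K_{Y_t}+T_t)|_S$. The divisor $K_{Y_t}$ has an effective $\QQ$-representative not containing $T_t$, because $K_Y$ is semiample. Hence $L_S\ge_\QQ K_S$.

Lemma~\ref{lem:mult} bounds the multiplicities of $T_t$ by $28$, and normalization does not increase multiplicities. Proposition~\ref{prop:surface} therefore applies. On any smooth surface $U$ dominating $S$ and $\tT$ birationally, $K_U+m_1(28)L_S$ is pseudoeffective.

\smallskip\noindent\textbf{Comparison with the canonical polarization.}
Pull back to a common resolution of $Y$ and $Y_t$, with compatible canonical divisors. The difference $(14K_Y+T)-P$ is anti-nef over $Y$ and has effective pushforward to $Y$. It is effective by the negativity lemma, and it does not contain $T$.

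Let $e\ge1$ be the multiplicity of our component in $J$. Then $(\lambda/e)K_Y-T$ also has an effective representative not containing $T$. Restricting these two divisors to $U$ gives $(14+\lambda)L\ge_\QQ L_S$.

Hence $K_U+m_2L$ is pseudoeffective for $m_2=(14+\lambda)m_1(28)$. Its pushforward to $\tT$ is pseudoeffective as well.
\end{proof}

\subsection{Differentials along a general curve}

Take a general $H\in|NK_Z|$ as in Section~\ref{sec:models}, and put $\Gamma=g(T)\cap H$. This is an integral curve. Its strict transform on $\tH$ is $\Gamma'=T\cap\tH$, and its normalization is the smooth curve $\tG=h^{-1}(\tH)\in|NL|$. Put
\[
d=K\cdot\Gamma=NL^2.
\]
For a bundle on $\tG$, let $\mu_{\min}$ be the least slope of a nonzero quotient. Passing to a subsheaf of finite colength $\ell$ lowers $\mu_{\min}$ by at most $\ell$.

\begin{lemma}\label{lem:restrict}
For $N$ sufficiently large, $\mu_{\min}(\Omega_{\tT}|_{\tG})\ge-(m_2+1)d$.
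\end{lemma}

\begin{proof}
Proposition~\ref{prop:psef} gives $K_{\tT}\cdot\tG\ge-m_2d$. It remains to exclude an invertible quotient $Q$ of degree less than $-(m_2+1)d$.

Let $\mathcal V$ be the kernel of $\Omega_{\tT}\to Q$. It is a rank-two bundle with $c_1(\mathcal V)=K_{\tT}-NL$. As $N\to\infty$,
\[
c_1(\mathcal V)^2-4c_2(\mathcal V)\ge N^2L^2+2NK_{\tT}\cdot L+4(m_2+1)NL^2-O(1).
\]
Theorem~\ref{thm:bog} and the Hodge index theorem give an invertible subsheaf $M\subset\mathcal V$ with
\[
(2M-K_{\tT}+NL)\cdot L\ge NL^2+K_{\tT}\cdot L+2(m_2+1)L^2-o(1).
\]
Thus $(K_{\tT}+m_2L-M)\cdot L\le-L^2+o(1)$. For large $N$ this contradicts Theorem~\ref{thm:cp}.
\end{proof}

\begin{proposition}[A uniform slope bound]\label{prop:slope}
Let $\mathcal E$ be the pullback of $\Omega_Z$ to $\tG$, modulo torsion. There is an absolute constant $m_3$ such that $\mu_{\min}(\mathcal E)\ge-m_3d$ for $N$ sufficiently large and $H$ general.
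\end{proposition}

\begin{proof}
Let $\delta\ge0$ be the degree on $\tG$ of the conductor of $T$. Put $\gamma=\Gamma^2-(\Gamma')^2$, with the intersections taken on $H$ and $\tH$. This is the sum of the local numbers $\gamma(\Gamma)\ge0$ of Lemma~\ref{lem:duval}.

Since $\Gamma$ is a component of $J|_H\sim\lambda K|_H$, we have $(\Gamma')^2\le\Gamma^2\le\lambda d$. Adjunction on the smooth locus of $Y$ gives $K_{\tT}\cdot\tG+\delta=d+(\Gamma')^2$. By Proposition~\ref{prop:psef},
\begin{equation}\label{eq:budget}
\delta+\gamma=d+\Gamma^2-K_{\tT}\cdot\tG\le(1+\lambda+m_2)d.
\end{equation}

Consider the generically surjective map
\[
h^*\Omega_Y|_{\tG}\longrightarrow\Omega_{\tT}|_{\tG}.
\]
Its kernel is a line bundle receiving a nonzero map from $h^*\OO_Y(-T)|_{\tG}$. The kernel therefore has degree at least $-(\Gamma')^2\ge-\lambda d$.

The cokernel has length at most $\delta$. Indeed, $\tG$ meets the curves along which $h$ is not an immersion transversally and at general points. At such a point choose coordinates $(u,x,y)$ on $Y$ in which the image curve is $x=y=0$. Let $e\ge2$ be the least order of $h^*x$ and $h^*y$ along the curve upstairs. The cokernel has length $e-1$ there. The conductor is contained in the ideal $(x,y)$, so its order is at least $e$.

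Lemma~\ref{lem:restrict} now gives
\[
\mu_{\min}(h^*\Omega_Y|_{\tG})\ge-(\lambda+m_2+1)d-\delta.
\]

Finally, $\mathcal E$ is a subsheaf of $h^*\Omega_Y|_{\tG}$ of full rank. On $Z^\circ$, the image of $\Omega_Z^3\to\omega_Z$ is the Jacobian ideal times $\omega_Z$, and $g$ is crepant. The colength of $\mathcal E$ is thus the sum of the local numbers $j(\Gamma)$. By Lemma~\ref{lem:duval} it is at most $120\gamma$. In view of \eqref{eq:budget}, we may take $m_3=121(1+\lambda+m_2)$.
\end{proof}

\section{Proof of the Noether inequality and its consequences}

\subsection{The second Chern number}

We work on $Z$, since the canonical twists of $\Omega_Y|_{\tH}$ are not nef along the curves contracted by $g$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $N$ and $H$ so that Proposition~\ref{prop:slope} holds for each of the finitely many components of $J$. Put $\mathcal F=\Omega_Z|_H$ and $a=\max(2m_0,m_3)$. Let $\xi$ be the tautological class on $\PP(\mathcal F)=\operatorname{Proj}\operatorname{Sym}\mathcal F$.

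We claim that $\xi+aK$ is nef. It is positive on curves in the fibres over $H$. For the other curves, it suffices to show that the pullback of $\mathcal F(aK)$ to the normalization of every integral curve $\Gamma\subset H$ is nef modulo torsion. If $\Gamma\not\subset J$, this holds because the sections $\theta_i$ of Section~\ref{sec:jac} generate $\mathcal F(2m_0K)$ at the generic point of $\Gamma$. If $\Gamma\subset J$, it follows from Proposition~\ref{prop:slope}, since a bundle on a smooth complex curve is nef when $\mu_{\min}\ge0$. This proves the claim.

Embed $Z$ in $\PP^n$. Along $H$ it is a local complete intersection, so there is a resolution by vector bundles
\[
0\longrightarrow\mathcal N^\vee|_H\longrightarrow\Omega_{\PP^n}|_H\longrightarrow\mathcal F\longrightarrow0,
\]
where $\mathcal N$ is the normal bundle. This defines the Chern classes of $\mathcal F$, and $c_1(\mathcal F)=K|_H$.

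To compute $c_2(\mathcal F)$, note that the virtual cotangent class of $H$ is $[\mathcal F]-[\OO_H(-NK)]$. The cotangent class of $\tH$ is $[\Omega_Y|_{\tH}]-[\OO_{\tH}(-NK)]$. Noether's formula $12\chi(\OO)=c_1^2+c_2$ holds for both surfaces; for $H$ it is Riemann--Roch for local complete intersections \cite[Corollary 18.3.1]{Ful}. The singularities of $H$ are Du Val, so the two surfaces have the same $\chi(\OO)$ and $c_1^2$. They therefore have the same $c_2$, and \eqref{eq:c2H} gives
\[
\deg c_2(\mathcal F)=N\,K_Y\cdot c_2(Y).
\]

The fibres of $\PP(\mathcal F)\to H$ have dimension two, except for finitely many of dimension three. Hence $\PP(\mathcal F)$ has the expected dimension four as the zero scheme of a section of $\mathcal N(1)$ on the Cohen--Macaulay variety $\PP(\Omega_{\PP^n}|_H)$. Its cycle is the top Chern class of that bundle. Consequently $\xi^2$, $\xi^3$ and $\xi^4$ push forward to $1$, $c_1(\mathcal F)$ and $c_1(\mathcal F)^2-c_2(\mathcal F)$. Nefness gives
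\[
0\le(\xi+aK)^4=N\bigl((6a^2+4a+1)V-K_Y\cdot c_2(Y)\bigr).
\]
Since $a$ is an absolute constant, the theorem follows.
\end{proof}

\subsection{Baskets and plurigenera}

\begin{proof}[Proof of Theorem~\ref{thm:basket}]
For $r\ge2$ we have $r\le\frac43(r-1/r)$. The inequality now follows from \eqref{eq:reid}, \eqref{eq:ch} and Theorem~\ref{thm:main}.

For the order of the bound, take the product of two genus-two curves and a hyperelliptic curve of genus $q\ge2$. Let $Y$ be its quotient by the diagonal hyperelliptic involution. It has ample canonical divisor and $72(q+1)$ singular points, all of type $\frac12(1,1,1)$. Thus $V=24(q-1)$ and $\sum r=144(q+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rr}]
Formula \eqref{eq:reid} gives $24\chi\ge-K_Y\cdot c_2(Y)$. Together with Theorem~\ref{thm:main} and \eqref{eq:ch}, this bounds $|\chi|$ by an absolute multiple of $V$. The basket term in \eqref{eq:rr} lies between $0$ and $\frac{m-1}8\sum r$. Apply Theorem~\ref{thm:basket}.
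\end{proof}

\subsection{Indices and the number of volumes}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Landau's theorem \cite{Lan}, positive integers with sum at most $n$ have least common multiple at most $\exp(O(\sqrt{n\log n}))$. Theorem~\ref{thm:basket} therefore bounds the Cartier index $I$ of $K_Y$ by a number $I_0=\exp(O(\sqrt{v\log v}))$.

The divisor $IK_Z$ is Cartier by the base point free theorem, and it is ample. Koll\'ar's effective base point free theorem \cite[Theorem 1.1]{Kol} shows that a multiple depending only on the dimension is free. Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity make a further such multiple very ample. This proves (a).

For $m=2$, formula \eqref{eq:rr} reads
\[
V=2P_2+6\chi-\sum_{(b,r)\in\mathcal B}\frac{b(r-b)}r.
\]
Thus $IV$ is an integer. There are at most $vI_0^2$ positive fractions not exceeding $v$ with denominator at most $I_0$. This proves (b).

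By \eqref{eq:rr}, the plurigenera are determined by $\mathcal B$ and the integers $\chi$, $P_1$ and $P_2$. These integers are $O(v)$, by Theorem~\ref{thm:rr} and its proof and because $P_1\le P_2$. There are fewer than $r$ basket types of index $r$. Hence the number of baskets with $\sum r=n$ is at most the coefficient of $x^n$ in $\prod_{r\ge1}(1-x^r)^{-r}$. At $x=e^{-s}$ the logarithm of this product is $O(s^{-2})$. Taking $s=n^{-1/3}$ bounds the coefficient by $\exp(O(n^{2/3}))$. Theorem~\ref{thm:basket} now gives (c).
\end{proof}

\end{document}
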